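\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\begin{document}

\begin{center}
\textbf{\large Absolutely convergent Fourier series. The structure
of functions with bounded norm and bounded inverse}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
{\small \textsc{Abstract.} Let $A(G)$ be the algebra of absolutely
convergent Fourier series on a compact abelian group $G$. We
describe the functions $f$ such that both $f$ and $1/f$ have norm
at most $M$, and in particular the unimodular functions of norm at
most $M$. Each of them is the product of an exponential $e^g$ and
of $m$ Blaschke factors of characters, placed on cosets of open
subgroups, where $\|g\|_{A(G)}+m$ is bounded in terms of $M$
alone. This is a Beurling--Helson theorem for one function instead
of the sequence of its powers, and it contains the uniform version
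of Cohen's idempotent theorem. It follows that the logarithm in
the Wiener--L\'evy theorem is norm controlled, and that for a real
function $\varphi$ on the circle with $\varphi(0)=0$ the norms of
$e^{i\varphi}$ and $e^{i\sqrt2\varphi}$ control the norm of
$\varphi$. The bounds are not effective.

References: 17 items.}
\end{quotation}

\quad

Let $G$ be a compact abelian group and $\Gamma$ its dual. We write
both groups additively and denote by $\langle k,x\rangle$ the value
of $k\in\Gamma$ at $x\in G$. The Wiener algebra $A(G)$ consists of
the functions
$$
f(x)=\sum_{k\in\Gamma}\widehat f(k)\langle k,x\rangle,
\qquad \|f\|_{A(G)}=\sum_{k\in\Gamma}|\widehat f(k)|<\infty .
$$
The main example is the circle $G=\mathbb T=\mathbb R/2\pi\mathbb Z$.

Beurling and Helson [1] proved that a continuous map
$\varphi:\mathbb T\to\mathbb T$ is linear if the norms
$\|e^{in\varphi}\|_{A(\mathbb T)}$, $n\in\mathbb Z$, are bounded.
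Kahane conjectured that growth $o(\log|n|)$ already forces
linearity (see [2]). Lebedev [3] was the first to allow any growth
at all, namely $o((\log\log|n|/\log\log\log|n|)^{1/12})$. Konyagin
and Shkredov [4] reached $(\log|n|)^{1/22-\varepsilon}$, and
Sanders [5] reached $(\log|n|)^{1/8-\varepsilon}$. Recently Ohrysko
[6] proved the conjecture, by a lower bound for the averages of the
norms over $n$.

All these arguments use many powers of $e^{i\varphi}$ at once. They
leave aside the inverse problem behind them: \emph{which unimodular
functions have norm at most $M$?} For functions with values $0$ and
$1$ the corresponding problem is solved by Cohen's idempotent
theorem [7], in the uniform form due to Green and Sanders [8]. Here
we solve it for unimodular functions and, more generally, for all
$f$ such that $f$ and $1/f$ have norm at most $M$.

Characters and exponentials of functions of bounded norm are
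obvious examples. They are not enough. For $|a|<1$ the Blaschke
factor $(e^{it}-a)/(1-\overline ae^{it})$ has norm $1+2|a|<3$. Its
argument is $t+s_a(t)$, where
$$
s_a(t)=2\arg(1-ae^{-it})=-2\,\mathrm{Im}\sum_{l\geq1}\frac{a^le^{-ilt}}{l},
\qquad |s_a|<\pi,
\eqno(1)
$$
and $\|s_a\|_{A(\mathbb T)}=-2\log(1-|a|)$ is unbounded. We shall
see that essentially nothing else can happen.

Call a function $b$ on $G$ \emph{elementary} if there is a coset
$W$ of an open subgroup of $G$ such that $b=1$ outside $W$ and
$$
b(x)=\zeta\,\frac{\langle k,x\rangle-a}{1-\overline a\langle k,x\rangle},
\qquad x\in W,
$$
where $k\in\Gamma$, $|a|<1$, $|\zeta|=1$. Such a function is
unimodular, has norm at most $5$, and its reciprocal is again
elementary. If $G$ is connected, then $W=G$.

\quad

\textbf{Theorem 1.} \emph{For every $M\geq1$ there is a constant
$C(M)$ with the following property. Let $G$ be a compact abelian
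group and let $f$ be an invertible element of $A(G)$ with
$\|f\|_{A(G)}\leq M$ and $\|1/f\|_{A(G)}\leq M$. Then
$$
f=e^g\,b_1b_2\cdots b_m,\qquad \|g\|_{A(G)}+m\leq C(M),
$$
where $b_1,\ldots,b_m$ are elementary functions.}

\quad

Conversely, every such product and its reciprocal have norm at most
$5^{C(M)}$, so the description is complete. Taking arguments and
moduli, we get two corollaries.

\quad

\textbf{Corollary 1.} \emph{Let $\varphi:\mathbb T\to\mathbb T$ be
a continuous map of degree $d$, lifted to a real function on
$\mathbb R$, and let $\|e^{i\varphi}\|_{A(\mathbb T)}\leq M$. Then
$$
\varphi(t)=d\cdot t+\mathrm{const}+g(t)+\sum_{j=1}^m s_{a_j}(q_jt),
\qquad \|g\|_{A(\mathbb T)}+m\leq C(M),
$$
where $g$ is real, $|a_j|<1$ and $q_j\in\mathbb Z$. In particular,}
$$
|\varphi(t)-d\cdot t-\varphi(0)|\leq2\pi C(M).
\eqno(2)
$$

\textbf{Corollary 2.} \emph{Under the assumptions of Theorem 1 we
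have $\|\log|f|\,\|_{A(G)}\leq C(M)$.}

\quad

Applied to $n\varphi$, estimate (2) shows that
$\|e^{in\varphi}\|_{A(\mathbb T)}\to\infty$ for every nonlinear
$\varphi$. This contains the Beurling--Helson theorem and gives a
negative answer to the question in [3, Remark 5]. The full
decomposition gives more: it allows us to estimate the argument in
the norm of $A(\mathbb T)$ itself.

\quad

\textbf{Theorem 2.} \emph{Let $\varphi$ be a real continuous
function on $\mathbb T$ with $\varphi(0)=0$ and
$\|e^{i\varphi}\|_{A(\mathbb T)}\leq M$.}

(a) \emph{If $\max\varphi-\min\varphi\leq2\pi-\varepsilon$, where
$\varepsilon>0$, then
$\|\varphi\|_{A(\mathbb T)}\leq C_1(M,\varepsilon)$.}

(b) \emph{If $\|e^{i\alpha\varphi}\|_{A(\mathbb T)}\leq M$ for an
irrational $\alpha$, then
$\|\varphi\|_{A(\mathbb T)}\leq C_2(M,\alpha)$.}

\quad

The functions $s_a$, $0<a<1$, and their integer multiples show that
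(a) fails for $\varepsilon=0$ and that (b) fails for rational
$\alpha$.

The closest earlier result, and our main tool, is J. L. Taylor's
factorization theorem for invertible elements of a measure algebra
[9]. It contains no bounds, and for the algebra $\ell^1(\Gamma)$ it
says nothing. We apply it to an ultraproduct of such algebras,
which takes two steps. First, the ultraproduct does not in general
satisfy Taylor's axioms. We prove that its quotient by the radical
does (Lemmas 1--3). Second, Taylor's factors live on abstract
locally compact groups. We prove that they come from finite
subgroups and arithmetic progressions in $\Gamma$ (Lemmas 4--8).
The use of ultraproducts to attach locally compact groups to
approximate ones is familiar from the work of Hrushovski [10] and
of Breuillard, Green and Tao [11]. The choice of a shortest element
in Lemma 8 is modelled on [11].

We now state the results that we quote. Let $S$ be a compact
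abelian semigroup with identity and jointly continuous
multiplication. Let $M(S)$ be the convolution algebra of measures
on $S$, with unit $\delta$. An \emph{$L$-algebra} is a closed
subalgebra of $M(S)$ which, together with a measure $\lambda$,
contains all measures absolutely continuous with respect to
$|\lambda|$. These are convolution measure algebras in the sense of
[12]. A \emph{group algebra} is an $L$-algebra that is isomorphic,
with preservation of norm and order, to $L^1(H)$ for some locally
compact abelian group $H$. We identify it with $L^1(H)$.

\quad

\textbf{Taylor's theorem} ([9], see also [13]). \emph{Let
$\mathcal N$ be a semisimple $L$-algebra containing $\delta$. Every
invertible element of $\mathcal N$ has the form
$e^\omega*\lambda_1*\cdots*\lambda_m$, where $\omega\in\mathcal N$
and each $\lambda_j$ is an invertible element of
$\mathbb C\delta+\mathcal L_j$ for some group algebra
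$\mathcal L_j\subseteq\mathcal N$.}\footnote{One may also state the
theorem with algebras lying between $L^1(H)$ and its radical in
$M(H)$. The maximal ideal spaces are the same, so the two versions
are equivalent by the Arens--Royden theorem.}

\quad

We also use three classical facts. An element of a commutative
unital Banach algebra is an exponential if its Gelfand transform
has a continuous logarithm [14, Ch. III]. Every locally compact
abelian group has the form $\mathbb R^d\times H_1$, where $H_1$ has
a compact open subgroup [15, \S~24]. Every nonvanishing continuous
function on a compact connected abelian group is a character times
the exponential of a continuous function [16].

\quad

\emph{Proof of Theorem 1.} Suppose that the theorem fails for some
$M$. Then there are groups $G_n$ and functions $f_n$ on them which
satisfy the assumptions but have no factorization with
$\|g\|+m\leq n$. Let $\Gamma_n$ be the dual of $G_n$. Fix a free
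ultrafilter on the positive integers. Until the end of this proof,
limits in $n$ are taken along this ultrafilter, and ``almost all
$n$'' refers to it. If a limit relation holds for every sequence of
points $x_n\in E_n$, then it holds uniformly on the sets $E_n$, as
one sees by choosing nearly the worst points. We use this without
further comment.

Let $\mathcal M$ be the ultraproduct of the convolution algebras
$\ell^1(\Gamma_n)$. Its elements are the bounded sequences
$\mu=(\mu_n)$, $\mu_n\in\ell^1(\Gamma_n)$, with the norm
$\|\mu\|=\lim\|\mu_n\|_1$, modulo the sequences of norm zero. It is
a commutative Banach algebra. We denote its unit by $\delta$ and
convolution powers by $\mu^j$. Put $X=\prod G_n$ and
$$
\check\mu_n(y)=\sum_{k\in\Gamma_n}\mu_n(k)\langle k,y\rangle
\quad(y\in G_n),\qquad
\check\mu(x)=\lim\check\mu_n(x_n)\quad(x\in X).
$$
Call $\mu$ elementary if it has a representing sequence for which
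the functions $\check\mu_n$ are elementary. It suffices to prove
the following assertion.

\begin{quote}
$(*)$ Every invertible element of $\mathcal M$ is the product of an
exponential and finitely many elementary elements.
\end{quote}

\noindent Indeed, $(\widehat f_n)$ is invertible in $\mathcal M$.
So $(*)$ gives $f_n=e^{g_n}b_{1,n}\cdots b_{m,n}(1+u_n)$ with $m$
fixed, $\|g_n\|$ bounded and $\lim\|u_n\|=0$. Adding $\log(1+u_n)$
to $g_n$, we contradict the choice of $f_n$.

We write $\mu\geq0$ if the $\mu_n$ can be taken nonnegative, and
then we take them so. We put $|\mu|=(|\mu_n|)$. A positive element
of norm one is called a probability element, and we represent it by
probability measures. The norm is additive on positive elements, so
bounded monotone families converge in norm. For $\mu\geq0$ let
$B(\mu)$ be the closure of the set of elements $(a_n\mu_n)$, where
the functions $a_n$ are uniformly bounded. It contains all $\nu$
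with $|\nu|\leq\mu$. Any countable subset of $\mathcal M$ lies in
some $B(\mu)$.

\quad

\textbf{Lemma 1.} \emph{Let $\chi$ be a linear functional on
$\mathcal M$ of norm at most one, and let $\mu\geq0$. There are
functions $\chi_n$ on $\Gamma_n$ with $|\chi_n|\leq1$ such that
$$
\chi(\nu)=\lim\sum_k\chi_n(k)\nu_n(k),\qquad\nu\in B(\mu).
$$
If $\chi_n'$ is another such sequence, then
$\lim\int|\chi_n-\chi_n'|\,d\mu_n=0$.}

\quad

\emph{Proof.} The map $(a_n)\mapsto\chi((a_n\mu_n))$ is a bounded
functional on the ultraproduct of the spaces $L^2(\mu_n)$, which is
a Hilbert space. Hence it equals $\lim\int a_n\chi_n\,d\mu_n$ for
some $\chi_n\in L^2(\mu_n)$. Take
$a_n=\overline{\chi_n}/|\chi_n|$ where $|\chi_n|>1$, and $a_n=0$
elsewhere. This gives $\lim\int(|\chi_n|-1)_+\,d\mu_n=0$. So we may
truncate $\chi_n$ at modulus one without changing the formula for
uniformly bounded $a_n$. The formula extends to $B(\mu)$ by
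continuity. For uniqueness, take for $a_n$ the conjugate sign of
$\chi_n-\chi_n'$. This proves the lemma.

\quad

We say that $(\chi_n)$ \emph{represents} $\chi$ on $B(\mu)$. Let
$\Delta$ be the set of nonzero multiplicative functionals on
$\mathcal M$. For $\chi\in\Delta$ the definition gives
$\chi_n(k+l)\approx\chi_n(k)\chi_n(l)$ only in a weak sense,
against functions of the form $a(k)b(l)$. The next lemma shows that
this relation holds at most points.

\quad

\textbf{Lemma 2.} \emph{Let $\chi\in\Delta$, let $\mu,\nu$ be
probability elements, and let $(\chi_n)$ represent $\chi$ on
$B(\mu+\nu+\mu*\nu)$. Then}
$$
\lim\iint|\chi_n(k+l)-\chi_n(k)\chi_n(l)|^2\,d\mu_n(k)\,d\nu_n(l)=0.
$$

\emph{Proof.} By uniqueness we may assume that $(\chi_n)$
represents $\chi$ on all the spaces $B(\mu^i*\nu^j)$. Put
$D_n(k,l)=\chi_n(k+l)-\chi_n(k)\chi_n(l)$, and let $v$ be the limit
in the statement. Multiplicativity of $\chi$ on the elements
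$(a_n\mu_n)$ and $(b_n\nu_n)$ gives
$$
\lim\sup_{|a|,|b|\leq1}
\bigg|\iint D_n(k,l)a(k)b(l)\,d\mu_n(k)\,d\nu_n(l)\bigg|=0.
\eqno(3)
$$
Let $\omega_n$ be the image of the measure
$\overline{D_n}\,(\mu_n\otimes\nu_n)$ under addition. Then
$|\omega|\leq2\mu*\nu$, and (3) gives $\chi(\omega)=v$.

Fix $j$. Take independent random elements $k_1,\ldots,k_j$ with law
$\mu_n$ and $l_1,\ldots,l_j$ with law $\nu_n$. For a permutation
$\tau$ of $\{1,\ldots,j\}$ put
$$
P_\tau=\prod_{i=1}^jD_n(k_i,l_{\tau(i)}),\qquad
Y=\chi_n(k_1+\cdots+k_j+l_1+\cdots+l_j).
$$
For every $\tau$ we have $\lim\mathbb E|P_\tau|^2=v^j$ and
$\lim\mathbb E\,Y\overline{P_\tau}=\chi(\omega^j)=v^j$. Suppose that
$\tau(i)\neq\tau'(i)$, and fix all variables except $k_i$ and
$l_{\tau(i)}$. Then $P_\tau\overline{P_{\tau'}}$ is the product of
$D_n(k_i,l_{\tau(i)})$, a bounded function of $k_i$ and a bounded
function of $l_{\tau(i)}$. By (3),
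$\lim\mathbb E\,P_\tau\overline{P_{\tau'}}=0$. Since $|Y|\leq1$,
the Cauchy--Schwarz inequality for $Y$ and $\sum_\tau P_\tau$ gives
$j!\,v^j\leq(j!\,v^j)^{1/2}$. Thus $j!\,v^j\leq1$ for all $j$, and
$v=0$. This proves the lemma.

\quad

With Lemma 2 at hand we can imitate Taylor's construction of the
structure semigroup [12].

\quad

\textbf{Lemma 3.} \emph{There are a compact abelian semigroup $S$
with identity and a unital homomorphism $\theta:\mathcal M\to M(S)$
with the following properties.}

(i) \emph{The map $\theta$ is positive and preserves the norms of
positive elements. Its kernel is the radical of $\mathcal M$.}

(ii) \emph{If $\mu\geq0$ and $\lambda$ is absolutely continuous
with respect to $\theta\mu$, then there is $\nu\in B(\mu)$ with
$\theta\nu=\lambda$ and $\theta|\nu|=|\lambda|$. If $\lambda\geq0$,
one can take $\nu\geq0$.}

(iii) \emph{The image $\mathcal N=\theta\mathcal M$ is a semisimple
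$L$-algebra.}

\quad

\emph{Proof.} Let $S$ be the product of closed unit discs indexed
by $\Delta$, with coordinatewise multiplication and coordinates
$z_\chi$. Suppose that $F\in C(S)$ depends only on the coordinates
indexed by $\chi^1,\ldots,\chi^j$. For $\nu\in\mathcal M$ represent
these functionals on $B(|\nu|)$ and put
$$
F\cdot\nu=\big(F(\chi_n^1,\ldots,\chi_n^j)\,\nu_n\big).
$$
By Lemma 1 this does not depend on the choices, and
$\|F\cdot\nu\|\leq\|F\|_\infty\|\nu\|$. By continuity $\mathcal M$
becomes a $C(S)$-module, in which $|F\cdot\nu|=|F|\cdot|\nu|$.
Define $\theta\nu$ by letting $\int F\,d\theta\nu$ be the total
mass of $F\cdot\nu$, that is, $\lim\sum_k(F\cdot\nu)_n(k)$. Then
$\theta$ is positive, preserves total mass, and satisfies
$\theta\delta=\delta$ and $\theta(F\cdot\nu)=F\,\theta\nu$.

Let $F$ be a monomial in the coordinates and their conjugates.
Lemma 2 gives $F\cdot(\mu*\nu)=(F\cdot\mu)*(F\cdot\nu)$. So the
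functional $\nu\mapsto\int F\,d\theta\nu$ belongs to $\Delta$, and
for $F=z_\chi$ it is $\chi$. The monomials are multiplicative on
$S$ and span a dense subspace of $C(S)$. Hence $\theta$ is a
homomorphism, and its kernel is the radical. This proves (i).

For $\mu\geq0$ we have $\|F\cdot\mu\|=\int|F|\,d\theta\mu$. So
$F\mapsto F\cdot\mu$ extends to an isometry of $L^1(\theta\mu)$
into $B(\mu)$ which preserves moduli. This proves (ii).

Since $|\theta\nu|\leq\theta|\nu|$, every measure in the closure of
$\mathcal N$ is absolutely continuous with respect to some
$\theta\mu$, $\mu\geq0$. Thus (iii) follows from (i) and (ii). This
proves the lemma.

\quad

Let $\mathcal L=L^1(H)$ be a group algebra in $\mathcal N$. We
relate $H$ to the groups $G_n$. For $x\in X$ the functional
$\mu\mapsto\check\mu(x)$ belongs to $\Delta$. Let $z_x$ be the
corresponding coordinate on $S$. The element
$\mu^x=z_x\cdot\mu$ is obtained by translating each $\check\mu_n$
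by $x_n$. Multiplication by $z_x$ is an operator $T_x$ on
$\mathcal L$, and $|T_x\lambda|\leq|\lambda|$, $T_xT_y=T_{x+y}$,
$T_0=I$. By the first property $T_x$ is multiplication by a
function $p(x)\in L^\infty(H)$. This function is not zero, and it
defines a multiplicative functional on $L^1(H)$, so it is a
character of $H$. We obtain a homomorphism $p:X\to\widehat H$ such
that
$$
\theta(\mu^x)=p(x)\,\theta\mu,\qquad
\check\mu(x)=\int_Hp(x)\,d\theta\mu
\qquad\text{whenever }\theta\mu\in\mathcal L.
\eqno(4)
$$

Next we reduce Taylor's factors to two kinds. This computation is
standard (compare [9]). We denote by $m_K$ the normalized Haar
measure of a compact group $K$.

\quad

\textbf{Lemma 4.} \emph{The group of invertible elements of
$\mathbb C\delta+L^1(H)$ is generated by the exponentials and by
the following elements:}

(A) \emph{$\delta-\gamma m_K+\delta_h*(\gamma m_K)$, where $K$ is a
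compact open subgroup of $H$, $\gamma\in\widehat K$ and $h\in H$;}

(B) \emph{$\delta-2\gamma\rho$, where $\mathbb R\times K$ is an open
subgroup of $H$, $K$ is compact, $\gamma\in\widehat K$, and $\rho$
is the measure $e^{-t}dt\otimes m_K$ on $[0,\infty)\times K$.}

\quad

\emph{Proof.} Write $H=\mathbb R^d\times H_1$ and
$\widehat H=\mathbb R^d\times Y$, where $H_1$ and its dual $Y$ have
compact open subgroups. The compact open subgroups of $Y$ are the
annihilators $K^\perp$ of those of $H_1$. Up to a constant factor,
the transform of an invertible element is a nonvanishing continuous
function $u$ on $\widehat H$ that tends to $1$ at infinity. It is
enough to factor $u$ modulo functions $e^v$ with
$v\in C_0(\widehat H)$. So we may assume that $u=1$ outside a
compact set.

Let $d\geq1$. There is a continuous logarithm $v$ of $u$ which
vanishes when the first coordinate is large and negative. If
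$d\geq2$, it has compact support, because the exterior of a ball is
connected. If $d=1$, then $v(+\infty,y)/2\pi i$ is a continuous
integer-valued function of $y$ with compact support. It is
therefore constant on the cosets of some $K^\perp$. The transform
of an element (B) equals $1-2/(1-i\xi)$, $\xi\in\mathbb R$, over
one such coset and equals $1$ over the others. This function of
$\xi$ winds once around zero. Dividing $u$ by integer powers of
these transforms, we make $v(+\infty,y)$ vanish for all $y$.

Let $d=0$. The identity component $Y_0$ of $Y$ is the intersection
of the compact open subgroups. On each coset of $Y_0$ the function
$u$ is the product of a character $h\in H$ of $Y$ and an
exponential. Extending the exponent continuously and correcting it
by a small function, we see that the same is true on a coset of a
compact open subgroup. By compactness one subgroup $K^\perp$ serves
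everywhere, and $u=1$ on all but finitely many of its cosets. The
transform of an element (A) equals $h$ on one coset of $K^\perp$
and equals $1$ on the others. This proves the lemma.

\quad

\textbf{Lemma 5.} \emph{Every element of $\mathcal N$ of the form}
(A) \emph{is the image of an elementary element of $\mathcal M$.}

\quad

\emph{Proof.} By the holomorphic functional calculus, the
idempotent $\gamma m_K$ lifts to an idempotent $e\in\mathcal M$,
and $e$ can be represented by idempotents $e_n$. Thus
$\check e_n=1_{W_n}$, where $W_n$ is open, closed and, for almost
all $n$, nonempty. By (4), $x_n\in W_n$ for almost all $n$ exactly
when $p(x)$ lies in a certain coset of $K^\perp$. Since $p$ is a
homomorphism, $W_n-W_n+W_n\subseteq W_n$ for almost all $n$. So
$W_n$ is a coset of an open subgroup $V_n$, and $\|e\|=1$.

By Lemma 3 the measure $\delta_h*(\gamma m_K)$ has a lift $\nu$ of
norm one. Replacing $\nu$ by $\nu*e$, we may assume that
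$\check\nu_n$ vanishes outside $W_n$. For $x\in\prod W_n$ the
number $\check\nu(x)$ is the value of $p(x)$ at $h$. Hence
$$
\check\nu_n(x)\,\overline{\check\nu_n(y)}\,\check\nu_n(z)\,
\overline{\check\nu_n(x-y+z)}\to1
$$
uniformly for $x,y,z\in W_n$. Translate $\check\nu_n$ to $V_n$, and
let $c_n(k)$ be its Fourier coefficients on this group. Integrating
the last relation, we get $\sum|c_n(k)|^4\to1$. On the other hand,
$\lim\sum|c_n(k)|=\|\nu\|\leq1$. So one coefficient tends to $1$ in
modulus, and the sum of the moduli of the others tends to zero.
Thus, up to an error of norm $o(1)$, the function $\check\nu_n$ is
$\zeta_n\langle k_n,\cdot\rangle1_{W_n}$, where $|\zeta_n|=1$ and
$k_n\in\Gamma_n$. Therefore $\delta-e+\nu$ is elementary. This
proves the lemma.

\quad

We turn to elements of the form (B). Passing to an open subgroup, we
assume in Lemmas 6--8 that $H=\mathbb R\times K$. Put
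$$
\mathcal A=\{\mu\in\mathcal M:\theta|\mu|\in L^1(H)\}.
$$
This is a closed subalgebra of $\mathcal M$. It contains $B(\mu)$
for each of its positive elements $\mu$, and
$\theta\mathcal A=L^1(H)$ by Lemma 3. Fix a probability element
$\eta$ with $\theta\eta=\rho$.

The difficulty is that the radical might hide the growth of the
convolution powers of $\eta_n$: each power might be spread over a
far larger set than the previous one. The next lemma excludes this.

\quad

\textbf{Lemma 6.} \emph{There are positive integers $N_n$ with the
following properties.}

(i) \emph{For every positive $\mu\in\mathcal A$,}
$$
\lim\mu_n\{k:\mu_n(k)<c/N_n\}\to0\qquad\text{as }c\to0.
$$

(ii) \emph{There is a positive $\sigma\in\mathcal A$ such that
$1/2\leq\|\sigma_n\|_1\leq1$, $\sigma_n(k)\leq1/N_n$ for all $k$,
and $\theta\sigma$ has an everywhere positive density on $H$.}

\quad

\emph{Proof.} The element $\delta-2\eta$ is invertible in
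$\mathcal M$, because its image is invertible. Let $R$ be the norm
of its inverse, and choose $m$ with $2^{m-1}>R$. Let $N_n$ be the
least cardinality of a set $E$ with $\eta_n^m(E)\geq1/2$.

Delete the $N_n-1$ largest atoms of $\eta_n^m$. What remains has
mass at least $1/2$, and its atoms are at most $1/N_n$. Convolve it
with a probability element whose image is the product of a Gaussian
measure and $m_K$. This gives (ii).

To prove (i), consider the seminorm
$$
Q(\mu)=\sup_{c>0}\ \lim\ \max\{|\mu_n|(E):\mathrm{card}\,E\leq cN_n\}
$$
on $\mathcal M$. It is monotone on positive elements, and
$$
Q(\mu)\leq\|\mu\|,\qquad Q(\mu*\nu)\leq\|\mu\|\,Q(\nu),\qquad
Q(\eta^m)\geq1/2.
$$
So $\mathcal J=\{\mu\in\mathcal A:Q(\mu)=0\}$ is a closed ideal of
$\mathcal A$. We claim that it contains no positive $\nu\neq0$.

Suppose that it does. Then $B(\nu)\subseteq\mathcal J$, so
$\theta\mathcal J$ contains $L^1(\theta\nu)$. A nonzero
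multiplicative functional on $\mathcal A$ vanishes on
quasinilpotent elements. It therefore factors through $\theta$ and
is given by a character of $H$. Such a functional cannot vanish on
$L^1(\theta\nu)$. Hence $\mathcal A/\mathcal J$ has no nonzero
multiplicative functionals, and $Q(\eta^j)^{1/j}\to0$ as
$j\to\infty$. For $j>m$ we have
$$
2^m\eta^m\leq\sum_{i=0}^{j-1}2^i\eta^i
=(\delta-2\eta)^{-1}*(\delta-2^j\eta^j).
$$
Applying $Q$, we get $2^{m-1}\leq R(1+2^jQ(\eta^j))$. The right
side tends to $R$, contrary to the choice of $m$. This proves the
claim.

Now let $\mu\in\mathcal A$ be positive. As $c$ decreases to zero,
the elements $(\mu_n1_{\{\mu_n<c/N_n\}})$ decrease and converge in
norm to some positive $\nu\in\mathcal A$. For all $c,c'>0$, sets of
cardinality at most $c'N_n$ have $\nu_n$-mass at most $cc'+o(1)$.
Hence $Q(\nu)=0$, and $\nu=0$. This proves the lemma.

\quad

We have $\widehat H=\mathbb R\times\widehat K$. Let $\Omega$ be the
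subgroup of those $x\in X$ for which $p(x)$ is trivial on $K$. For
$x\in\Omega$ write $p(x)$ as the character $e^{i\xi(x)t}$. Then
$\xi:\Omega\to\mathbb R$ is a homomorphism, and by (4)
$$
\check\eta(x)=\frac1{1-i\xi(x)}\quad(x\in\Omega),\qquad
\check\eta(x)=0\quad(x\notin\Omega).
\eqno(5)
$$
For $0<r\leq1$ define symmetric open neighbourhoods of zero by
$$
U_n(r)=\{y\in G_n:|\check\eta_n(y)-1|<r|\check\eta_n(y)|\},
$$
and put $\xi_n=\mathrm{Im}(1-1/\check\eta_n)$, so that $|\xi_n|<r$
on $U_n(r)$. By (5), if $x_n\in U_n(r)$ for almost all $n$, then
$x\in\Omega$ and $\xi(x)=\lim\xi_n(x_n)$. Conversely, if
$x\in\Omega$ and $|\xi(x)|<r$, then $x_n\in U_n(r)$ for almost all
$n$. Taking arguments in $(-\pi,\pi]$, put
$$
\Lambda_n(r)=\{k\in\Gamma_n:|\arg\langle k,y\rangle|\leq1
\text{ for all }y\in U_n(r)\}.
$$
Let $\mathcal E_0$ be the linear space of those $\mu\in\mathcal M$
that have a representing sequence with
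$|\mu_n|\leq(c/N_n)1_{\Lambda_n(r)}$ for some $c$ and $r$. Let
$\mathcal E$ be its closure. The next lemma rests on Fourier
estimates of Bogolyubov's type.

\quad

\textbf{Lemma 7.} (i) \emph{The spectral radius of every
$\mu\in\mathcal E$ equals $\sup_{x\in X}|\check\mu(x)|$.}

(ii) \emph{Every element of $L^1(H)$ has a lift in $\mathcal E$.
The lift of a positive element can be taken positive.}

(iii) \emph{The maps $p:X\to\widehat H$ and
$\xi:\Omega\to\mathbb R$ are surjective.}

\quad

\emph{Proof.} Below $c_1,c_2,\ldots$ are positive constants
independent of $n$ and $r$. Inequalities are asserted for almost
all $n$, and Haar measure on $G_n$ has total mass one.

Take $\sigma$ from Lemma 6. Parseval's identity and Lemma 6(i) for
$\sigma^2$ give
$$
\int_{G_n}|\check\sigma_n|^2\leq\frac1{N_n},\qquad
\int_{G_n}|\check\sigma_n|^4\geq\frac{c_1}{N_n}.
\eqno(6)
$$
Since $|\check\sigma_n|\leq1$, the set
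$Y_n=\{|\check\sigma_n|^2\geq c_1/2\}$ has measure at least
$c_1/(2N_n)$. By (4) and the Riemann--Lebesgue lemma, $p$ maps
$\prod Y_n$ into a compact subset of $\mathbb R\times\widehat K$.
Cover this subset by $j\leq c_2/r$ sets of the form
$I\times\{\gamma\}$, where $I$ is an interval of length $r/2$. Among
any $j+1$ elements of $\prod Y_n$, two differ by some $x\in\Omega$
with $|\xi(x)|<r$. So, for almost all $n$, among any $j+1$ points
of $Y_n$ two differ by an element of $U_n(r)$. Hence $j$ translates
of $U_n(r)$ cover $Y_n$, and $U_n(r)$ has measure at least
$c_3r/N_n$. At each $k\in\Lambda_n(r)$ the Fourier coefficient of
$1_{U_n(r)}$ is at least half of this measure in modulus.
Parseval's identity now gives
$$
\mathrm{card}\,\Lambda_n(r)\leq c_4N_n/r.
\eqno(7)
$$

Fix an integer $j\geq1$. For almost all $n$, if
$y\in U_n(r/(2j))$, then $y,2y,\ldots,jy$ lie in $U_n(r)$. It
follows that $|\arg\langle k,y\rangle|\leq1/j$ for
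$k\in\Lambda_n(r)$. Thus
$$
\underbrace{\Lambda_n(r)+\cdots+\Lambda_n(r)}_{j}
\subseteq\Lambda_n(r/(2j)).
\eqno(8)
$$
Let $\mu\in\mathcal E_0$. By (7), (8) and the Cauchy--Schwarz
inequality,
$$
\|\mu^j\|\leq\lim\,(2c_4jN_n/r)^{1/2}\|\mu_n\|_2\,
\|\check\mu_n\|_\infty^{j-1}
\leq c(\mu)\sqrt j\,\sup_{x\in X}|\check\mu(x)|^{j-1}.
$$
This gives (i) on $\mathcal E_0$. Both quantities in (i) are
continuous seminorms, so (i) holds on $\mathcal E$.

For (ii), fix $\varepsilon>0$. If $x\in\Omega$, then (4) gives
$$
\lim\sum_k\sigma_n(k)|\langle k,x_n\rangle-1|^2
=\int_H|e^{i\xi(x)t}-1|^2\,d\theta\sigma .
$$
So if $r$ is small enough, then
$\|\check\sigma_n(\cdot+y)-\check\sigma_n\|_\infty\leq\varepsilon$
for all $y\in U_n(r)$. For these $y$ and all $k$ we obtain from (6)
$$
\sigma_n^3(k)\,|\langle k,y\rangle-1|\leq
\int_{G_n}|\check\sigma_n(z+y)^3-\check\sigma_n(z)^3|\,dz
\leq\frac{3\varepsilon}{N_n}.
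$$
Hence $\{k:\sigma_n^3(k)\geq6\varepsilon/N_n\}$ is contained in
$\Lambda_n(r)$. Also $\sigma_n^3\leq1/N_n$. By Lemma 6(i) we get
$\sigma^3\in\mathcal E$, and therefore
$B(\sigma^3)\subseteq\mathcal E$. The density of $\theta\sigma^3$
is positive, so (ii) follows from Lemma 3(ii).

By (i), (ii) and (4), the transform of any element of $L^1(H)$ has
the same supremum of its modulus on $p(X)$ as on $\widehat H$. So
$p(X)$ is dense in $\widehat H$, and $\xi(\Omega)$ is dense in
$\mathbb R$. The set $\check\eta(X)$ is closed: for $w$ in its
closure, choose $x_n$ minimizing $|\check\eta_n(x_n)-w|$. By (5)
this gives $\xi(\Omega)=\mathbb R$. Thus $p(X)$ is a dense open
subgroup of $\widehat H$, and (iii) follows. This proves the lemma.

\quad

\textbf{Lemma 8.} \emph{Every element of $\mathcal N$ of the form}
(B) \emph{is the image of an elementary element of $\mathcal M$.}

\quad

\emph{Proof.} Let $\eta'\in\mathcal E$ be a probability element with
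$\theta\eta'=\rho$. Then $\check\eta'=\check\eta$ on $X$.
Approximating $\eta'$ by an element of $\mathcal E_0$, we find $r$
and $c>0$ such that the sets $\Lambda_n=\Lambda_n(r)$ satisfy, for
almost all $n$,
$$
\eta_n'(\Lambda_n)\geq3/4,\qquad \mathrm{card}\,\Lambda_n\geq cN_n.
\eqno(9)
$$
In particular, for $x\in X$,
$$
\text{if }\langle k,x_n\rangle\to1\text{ uniformly for }
k\in\Lambda_n,\text{ then }|\check\eta(x)|\geq1/2.
\eqno(10)
$$

We show that $\Lambda_n$ is essentially an arithmetic progression
of cosets of a finite subgroup. Put $U_n=U_n(r)$ and
$$
|k|=\sup_{y\in U_n}|\arg\langle k,y\rangle|,\qquad k\in\Gamma_n,
$$
so that $\Lambda_n=\{|k|\leq1\}$. By (7), $F_n=\{|k|=0\}$ is a
finite subgroup. Its annihilator $W_n$ is an open subgroup of $G_n$
containing $U_n$.

Let $k_n\in\Lambda_n\setminus F_n$. For those $x$ with
$x_n\in U_n$ for almost all $n$, put
$$
\ell(x)=\lim\frac{\arg\langle k_n,x_n\rangle}{|k_n|}.
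$$
Then $\sup|\ell|=1$, and $\ell(x+y)=\ell(x)+\ell(y)$ whenever all
three terms are defined. Being bounded, $\ell$ vanishes on the
group $\ker\xi$, so it depends only on $\xi(x)$. The map $\xi$ is
surjective, and a bounded additive function on an interval is
linear. Hence $\ell=\pm\xi/r$. It follows that there are
$\varepsilon_n\to0$ such that every $k\in\Lambda_n$, after a change
of sign if necessary, satisfies
$$
\big|\arg\langle k,y\rangle-|k|\,\xi_n(y)/r\big|\leq\varepsilon_n|k|,
\qquad y\in U_n.
\eqno(11)
$$

Since $\xi$ is surjective, every $x\in\Omega$ is a finite sum of
elements with $|\xi|<r$. Hence $x_n\in W_n$ for almost all $n$. If
we had $\Lambda_n=F_n$ for almost all $n$, then (10) would
contradict (5) for large $\xi(x)$. So we can choose
$q_n\in\Lambda_n\setminus F_n$ with $|q_n|$ least and with the sign
for which (11) holds. The same decomposition of $x$ gives
$$
\langle q_n,x_n\rangle=\exp\big(i|q_n|(\xi(x)/r+o(1))\big),
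\qquad x\in\Omega.
\eqno(12)
$$

Let $k\in\Lambda_n\setminus F_n$ satisfy (11), and let $l\geq1$ be
the integer part of $|k|/|q_n|$. When $\varepsilon_n\leq1/12$, we
get
$$
|k-lq_n|\leq|k|-l|q_n|+2\varepsilon_n|k|\leq\tfrac23|k|.
$$
We repeat this step, changing signs as needed, until we reach
$F_n$. Summing a geometric series, we obtain
$$
\Lambda_n\subseteq F_n+\{lq_n:|l|\leq3/|q_n|\}.
\eqno(13)
$$
We have $|q_n|\to0$. Indeed, if $\lim|q_n|=\tau>0$, take
$x\in\Omega$ for which $\xi(x)$ is a large multiple of
$2\pi r/\tau$. Then (12), (13) and (10) contradict (5).

Now put $L_n=r/|q_n|$, $a_n=1-1/L_n$ and
$$
\beta_n=(1-a_n)\sum_{l\geq0}a_n^l\,\delta_{lq_n}*m_{F_n},\qquad
\check\beta_n(y)=1_{W_n}(y)\,\frac{1-a_n}{1-a_n\langle q_n,y\rangle}.
$$
We claim that $\theta\beta=\rho$.

First, $\beta\in\mathcal E$. By (9) and (13),
$L_n\,\mathrm{card}\,F_n\geq c'N_n$ for some $c'>0$. Let $l_n$ be
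the integer part of $1/|q_n|$. For $0\leq l\leq l_n$ we have
$|lq_n|=l|q_n|$, so the cosets $lq_n+F_n$ are distinct and lie in
$\Lambda_n$. Therefore the part of $\beta_n$ with $l<jl_n$ is
bounded by $j/(c'N_n)$, and by (8) it is supported in
$\Lambda_n(r/(2j))$. The mass of the remaining part tends to
$e^{-j/r}$, which is small for large $j$.

Second, $\check\beta=\check\eta$ on $X$. For $x\in\Omega$ this
follows from (12) and (5). It remains to show that
$\check\beta(x)\neq0$ implies $x\in\Omega$. For such $x$ we have
$x_n\in W_n$ for almost all $n$, and
$L_n\arg\langle q_n,x_n\rangle$ has a finite limit. Choose
$y\in\Omega$ with $\xi(y)$ equal to this limit. By (12) and (13),
$\langle k,x_n-y_n\rangle\to1$ uniformly for $k\in\Lambda_n$. By
(10) and (5) we get $x-y\in\Omega$, so $x\in\Omega$.

By Lemma 7(i), the element $\beta-\eta'$ lies in the radical. This
proves the claim. Since $a_n\to1$, the identity
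$$
\frac{a-z}{1-az}=\frac1a-\frac{1+a}{a}\cdot\frac{1-a}{1-az}
$$
shows that $\delta-2\beta$ is elementary. Finally, by Lemma 7(iii)
there is $x\in X$ with $p(x)=(0,\gamma)$. The translate
$\delta-2\beta^x$ is elementary, and by (4) its image is
$\delta-2\gamma\rho$. This proves the lemma.

\quad

We can now prove $(*)$. Let $\mu\in\mathcal M$ be invertible. By
Lemma 3, Taylor's theorem applies to $\theta\mu$. By Lemmas 4, 5
and 8 there is a product $\nu$ of an exponential and finitely many
elementary elements such that $\theta\nu=\theta\mu$. Then
$\mu*\nu^{-1}-\delta$ lies in the radical, so $\mu*\nu^{-1}$ is an
exponential. This proves $(*)$, and with it Theorem 1.

\quad

\emph{Proof of Theorem 2.} (a) We need three consequences of (1).
The first two are
$$
s_a(Nt)=\sum_{b^N=a}s_b(t),\qquad
\|s_a-s_b\|_{A(\mathbb T)}\leq\frac{2|a-b|}{1-\max(|a|,|b|)}.
\eqno(14)
$$
The third is that, for positive integers $q$ and $q'$, the average
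of $s_a(q't)$ over the translations by multiples of $2\pi/q$ equals
$$
N^{-1}s_{a^N}(Nq't),\qquad N=q/\gcd(q,q').
\eqno(15)
$$

Suppose that functions $\varphi_n$ satisfy the assumptions of (a)
and that $\|\varphi_n\|_{A(\mathbb T)}\to\infty$. We pass to
subsequences freely, and we omit the index $n$ on $a_j$ and $q_j$.
Since $s_a(-t)=-s_{\overline a}(t)$, Corollary 1 gives
$$
\varphi_n(t)=g_n(t)+\sum_{j=1}^m\pm s_{a_j}(q_jt),
$$
where $q_j\geq1$, the number $m$ and the signs are fixed, and the
norms of $g_n$ are bounded.

We may assume that each ratio $q_i/q_j$ is either constant or has
height tending to infinity. (The height is the larger of the
numerator and the denominator in lowest terms.) By the first
formula in (14), we replace the frequencies in each class with
constant ratios by their greatest common divisor. The number of
terms stays bounded. Now any two frequencies are equal, or the
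height of their ratio tends to infinity.

We may also assume that each $|a_j|$ converges, and that for each
pair $a_i,a_j$ the right side of the inequality in (14) is either
bounded or tends to infinity. In the first case call $a_i$ and
$a_j$ \emph{close}. Move into $g_n$ the terms with
$\lim|a_j|<1$. Then move into $g_n$, one pair after another, the
pairs of terms with equal frequencies, opposite signs and close
parameters. The norms of $g_n$ remain bounded, so some terms are
left.

Let $q$ be the largest remaining frequency. Average $\varphi_n$
over the translations by multiples of $2\pi/q$, and replace $t$ by
$t/q$. By (15), the terms with smaller frequencies tend to zero
uniformly. We obtain functions
$$
\psi_n(t)=h_n(t)+\sum_{q_j=q}\pm s_{a_j}(t)+o(1)
$$
whose oscillation is at most $2\pi-\varepsilon$, where the norms of
$h_n$ are bounded. Let $a_1$ have the largest modulus in this sum.
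After a translation, $a_1=1-w_n$ with $w_n>0$ and $w_n\to0$.

If $a_j$ is close to $a_1$, then its term has the same sign as that
of $a_1$. In this case we may assume that $(1-a_j)/w_n\to\zeta_j$,
where $\mathrm{Re}\,\zeta_j\geq1$. Then
$s_{a_j}(w_nt)\to2\arg(\zeta_j+it)$ locally uniformly, and the
limit increases from $-\pi$ to $\pi$ on the real line. If $a_j$ is
not close to $a_1$, then $|1-a_j|/w_n\to\infty$, and
$s_{a_j}(w_nt)-s_{a_j}(0)\to0$ locally uniformly.

Let $J_u(\psi)$ be the mean of $\psi$ over $[0,u]$ minus its mean
over $[-u,0]$. We have $|J_u(e^{ikt})|\leq\min(|k|u,4/(|k|u))$, so
the sums $\sum_{l\geq1}|J_{2^lw_n}(h_n)|$ are bounded uniformly in
$n$. Consequently
$$
\lim_{L\to\infty}\ \limsup_{n\to\infty}\
\bigg|\frac1L\sum_{l=1}^LJ_{2^lw_n}(\psi_n)\bigg|=2\pi m',
$$
where $m'\geq1$ is the number of terms close to $a_1$. This is
impossible, because $|J_u(\psi_n)|\leq2\pi-\varepsilon$ for all
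$u$. Part (a) is proved.

(b) By (2), $|\varphi|\leq2\pi C(M)$. Choose integers $j,l$,
depending only on $M$ and $\alpha$, such that $\lambda=j+l\alpha$
satisfies $0<|\lambda|\leq1/(4C(M))$. The oscillation of
$\lambda\varphi$ is at most $\pi$, and
$\|e^{i\lambda\varphi}\|_{A(\mathbb T)}\leq M^{|j|+|l|}$. It
remains to apply (a) to $\lambda\varphi$. Theorem 2 is proved.

\quad

\textbf{Remarks.}

1. Wiener's theorem on $1/f$ has no uniform version: the norm of
$1/f$ cannot in general be estimated in terms of
$\|f\|_{A(\mathbb T)}$ and $\min|f|$ (see Nikolski [17]). So the
assumption on $1/f$ in Theorem 1 cannot be replaced by a lower
bound for $|f|$. Once $1/f$ is controlled, however, so is the
logarithm. Suppose that $f$ and $1/f$ have norm at most $M$ in
$A(\mathbb T)$ and that $|\arg f|\leq\pi-\varepsilon$. Then
Corollary 2, together with Theorem 2(a) for the argument of $f$,
bounds $\|\log f\|_{A(\mathbb T)}$ in terms of $M$ and
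$\varepsilon$.

2. Corollary 2 has an operator form. Let $f>0$ on $\mathbb T$, and
suppose that convolution by $\widehat f$ and its inverse have norm
at most $M$ on $\ell^1(\mathbb Z)$. Write
$\log f=h+\overline h$, where $h$ has only nonnegative frequencies
and real mean. Then $F=e^h$ is the outer function with $|F|^2=f$,
and $\|F^{\pm1}\|_{A(\mathbb T)}\leq e^{C(M)/2}$. Hence the
Wiener--Hopf operator $T_f$ on $\ell^1(\mathbb Z_+)$ has the inverse
$T_{1/F}T_{1/\overline F}$, of norm at most $e^{C(M)}$.

3. Theorem 1 contains the qualitative part of the Green--Sanders
theorem [8]. Let $E\subseteq G$ and $\|1_E\|_{A(G)}\leq M$. Apply
Theorem 1 to the unimodular function $1+1_E(x)(e^{it}-1)$ on
$G\times\mathbb T$, and compare the winding numbers in $t$ of the
two sides. It follows that $1_E$ is an integer combination of the
indicators of at most $C(2M+1)$ cosets of open subgroups.

4. The constant in Theorem 1 is the same for the tori of all
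dimensions and for all finite groups. On a cyclic group of prime
order, which is the setting used in [3], a coset is either a point
or the whole group. The factors attached to points can be absorbed
into $e^g$, so only Blaschke factors of characters remain.

5. Our proof gives no explicit bound for $C(M)$. In particular, it
gives no rate for $\|e^{in\varphi}\|_{A(\mathbb T)}\to\infty$ and
does not reprove the theorem of Ohrysko. For a piecewise linear map
$\varphi$ that is not linear, these norms are of order $\log|n|$
[2, Ch. VI]. So by (2) the constant $C(M)$ must grow at least
exponentially. We do not know whether $C(M)\leq e^{cM}$. Such a
bound would give
$\|e^{in\varphi}\|_{A(\mathbb T)}\geq c'\log|n|$ for every
nonlinear $\varphi$ and every sufficiently large $|n|$.

\quad

\begin{center}
\textbf{References}
\end{center}
\flushleft
\begin{enumerate}

\item A. Beurling, H. Helson, ``Fourier--Stieltjes transforms with
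bounded powers'', \emph{Math. Scand.}, \textbf{1} (1953), 120--126.

\item J.-P. Kahane, \emph{S\'eries de Fourier absolument
convergentes}, Springer, Berlin, 1970.

\item V. V. Lebedev, ``Absolutely convergent Fourier series. An
improvement of the Beurling--Helson theorem'', \emph{Funct. Anal.
Appl.}, \textbf{46}:2 (2012), 121--132; arXiv:1112.4892.

\item S. V. Konyagin, I. D. Shkredov, ``A quantitative version of
the Beurling--Helson theorem'', \emph{Funct. Anal. Appl.},
\textbf{49}:2 (2015), 110--121; arXiv:1401.4429.

\item T. Sanders, ``The quantitative Beurling--Helson theorem'',
arXiv:2604.07324 (2026).

\item P. Ohrysko, ``A proof of Kahane's conjecture in the Wiener
algebra'', arXiv:2610.14981 (2026).

\item P. J. Cohen, ``On a conjecture of Littlewood and idempotent
measures'', \emph{Amer. J. Math.}, \textbf{82} (1960), 191--212.

\item B. Green, T. Sanders, ``A quantitative version of the
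idempotent theorem in harmonic analysis'', \emph{Ann. of Math.},
\textbf{168} (2008), 1025--1054.

\item J. L. Taylor, ``The cohomology of the spectrum of a measure
algebra'', \emph{Acta Math.}, \textbf{126} (1971), 195--225.

\item E. Hrushovski, ``Stable group theory and approximate
subgroups'', \emph{J. Amer. Math. Soc.}, \textbf{25} (2012),
189--243.

\item E. Breuillard, B. Green, T. Tao, ``The structure of
approximate groups'', \emph{Publ. Math. IH\'ES}, \textbf{116}
(2012), 115--221.

\item J. L. Taylor, ``The structure of convolution measure
algebras'', \emph{Trans. Amer. Math. Soc.}, \textbf{119} (1965),
150--166.

\item J. L. Taylor, \emph{Measure Algebras}, CBMS Regional Conf.
Ser. in Math. 16, Amer. Math. Soc., Providence, 1973.

\item T. W. Gamelin, \emph{Uniform Algebras}, Prentice-Hall,
Englewood Cliffs, 1969.

\item E. Hewitt, K. A. Ross, \emph{Abstract Harmonic Analysis},
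Vol. I, Springer, Berlin, 1963.

\item E. R. van Kampen, ``On almost periodic functions of constant
absolute value'', \emph{J. London Math. Soc.}, \textbf{12} (1937),
3--6.

\item N. Nikolski, ``In search of the invisible spectrum'',
\emph{Ann. Inst. Fourier}, \textbf{49}:6 (1999), 1925--1998.

\end{enumerate}

\end{document}
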